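\documentclass[reqno,oneside,12pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amssymb,enumerate}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{pro}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\newtheorem*{thmC}{Theorem C}
\newtheorem*{thmD}{Theorem D}
\numberwithin{equation}{section}

\def\C{\mathbb{C}}
\def\R{\mathbb{R}}
\def\Z{\mathbb{Z}}
\def\P{\mathbb{P}}
\def\CC{\mathcal{C}}
\def\h{\mathfrak{h}}
\def\g{\mathfrak{g}}
\def\symp{\mathfrak{sp}}
\def\vol{\mathrm{vol}}
\def\reg{\mathrm{reg}}
\def\Aut{\mathsf{Aut}}
\def\End{\mathsf{End}}
\def\GL{\mathsf{GL}}
\def\Sp{\mathsf{Sp}}
\def\SU{\mathsf{SU}}
\def\NS{\mathrm{NS}}
\def\Id{\mathrm{Id}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\im}{im}
\newcommand{\summary}[1]{\begin{center}\begin{minipage}{12cm}\sl #1\end{minipage}\end{center}\vspace{0.2cm}}

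\begin{document}

\title[Holonomy, Lyapunov exponents and spectral gap]
{Automorphism groups of hyperk\"ahler manifolds: Holonomy, Lyapunov exponents and spectral gap}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\Gamma$ be a non-elementary group of automorphisms of an irreducible hyperk\"ahler manifold, containing a parabolic element. We prove that random products in $\Gamma$ have no zero Lyapunov exponent, with respect to any ergodic invariant measure with Zariski dense support, and that $\Gamma$ is strongly ergodic for the volume. The main step shows that the lagrangian fibrations of $\Gamma$ generate the holonomy algebra of a singular Ricci-flat metric, unless this metric is flat. In every even dimension we obtain projective hyperk\"ahler manifolds whose automorphism group has a unique invariant probability measure, a spectral gap, and a simple Lyapunov spectrum.

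\medskip
\noindent{\sc R\'esum\'e.} Nous d\'emontrons l'hyperbolicit\'e non uniforme et l'ergodicit\'e forte des groupes non \'el\'ementaires d'automorphismes de vari\'et\'es hyperk\"ahl\'eriennes qui contiennent un \'el\'ement parabolique.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{Random products of automorphisms}

\subsubsection{}
In this article $X$ is a compact irreducible hyperk\"ahler manifold of complex dimension $2g$, $\sigma$ is its holomorphic symplectic form, and $\vol$ is the probability measure proportional to $(\sigma\wedge\overline\sigma)^g$. Automorphisms preserve $\vol$ and the Beauville--Bogomolov form $q$. The positive lines of $(H^{1,1}(X;\R),q)$ form a hyperbolic space, and an automorphism is {\bf parabolic} if it acts on that space by a parabolic isometry.

\subsubsection{}
A parabolic automorphism $f$ fixes a unique primitive nef isotropic class $\ell\in\NS(X)$. A multiple of $\ell$ is the pull-back of an ample class by a lagrangian fibration
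\begin{equation}
p_\ell\colon X\to B_\ell .
\end{equation}
This is the SYZ conjecture. It was known for all known deformation types, and is now proved in general in \cite[Theorem 1.2]{EM} and \cite{OAI}. Some iterate of $f$ translates the smooth fibers of $p_\ell$, and Amerik and Cantat showed that the translation vector has maximal variation \cite[Theorem A]{AC}. So one parabolic automorphism is an integrable system with a non-degenerate twist.

\subsubsection{}
We ask what happens when two such systems are composed. From now on $\Gamma$ is a subgroup of $\Aut(X)$ such that
\begin{itemize}
\item[(H)] $\Gamma$ contains two parabolic elements with distinct fixed classes.
\end{itemize}
Equivalently, $\Gamma$ is non-elementary and contains a parabolic element. The sum of the two classes has positive square, so $X$ is projective \cite{Hu}. A {\bf periodic subvariety} is an irreducible closed subvariety, possibly a point, whose $\Gamma$-orbit is finite.

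\subsubsection{}
Let $\mu$ be a probability measure on $\Gamma$ whose support generates $\Gamma$ as a group. Let $w_n=\gamma_{n-1}\cdots\gamma_0$, where the $\gamma_i$ are independent and have law $\mu$. Assume
\begin{equation}\label{eq:moment}
\sum_\gamma\mu(\gamma)\log\Vert D\gamma\Vert_\infty<+\infty .
\end{equation}
For each ergodic $\Gamma$-invariant probability measure $\nu$, the complex linear cocycle $Dw_n$ has Lyapunov exponents $\lambda_1\geq\cdots\geq\lambda_{2g}$. They are symmetric about $0$, and $\nu$ is {\bf hyperbolic} if none of them vanishes. Kummer type and the number of holonomy factors are defined in \S\ref{par:intro_holonomy}.

\begin{thmA}
Let $\Gamma$ satisfy {\rm (H)}, and let $\mu$ generate $\Gamma$ and satisfy \eqref{eq:moment}.
\begin{enumerate}[\rm (1)]
\item Every ergodic $\Gamma$-invariant probability measure with Zariski dense support is hyperbolic.
\item If $(X,\Gamma)$ is of Kummer type, $\vol$ has exactly two exponents, each of multiplicity $g$. Otherwise the multiplicity of each exponent of $\vol$ is at most the number of holonomy factors.
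\item In particular, if no curve is contracted by the fibrations of all parabolic elements of $\Gamma$, the exponents of $\vol$ satisfy $\lambda_1>\lambda_2>\cdots>\lambda_g>0$.
\end{enumerate}
\end{thmA}

\subsubsection{}
The action of $\Gamma$ is {\bf strongly ergodic} if $\vol(A_j)(1-\vol(A_j))\to0$ for every sequence of Borel sets such that $\vol(\gamma A_j\triangle A_j)\to0$ for all $\gamma\in\Gamma$. A measure preserving action has a {\bf spectral gap} if the space $L^2_0$ of functions of mean zero contains no sequence of unit vectors with $\Vert u_j\circ\gamma-u_j\Vert\to0$ for all $\gamma$.

\begin{thmB}
Let $\Gamma$ satisfy {\rm (H)}.
\begin{enumerate}[\rm (1)]
\item The action of $\Gamma$ on $(X,\vol)$ is strongly ergodic.
\item Suppose that $X$ is the only periodic subvariety. Then the diagonal action on $X^k$ has a spectral gap for every $k\geq1$. For every generating $\mu$ there are $C>0$ and $\theta<1$ such that
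$$
\mathbb{E}\,\Big\vert\int(\varphi\circ w_n)\,\psi\;d\vol\Big\vert^2\leq C\theta^n\Vert\varphi\Vert^2\Vert\psi\Vert^2
\qquad\text{for all }\varphi,\psi\in L^2_0(X).
$$
\end{enumerate}
\end{thmB}

By the Borel--Cantelli lemma, the correlations of two given observables then decay exponentially along almost every sequence of automorphisms.

\subsubsection{}
The hypothesis of Theorem~B(2) fails for the natural actions on Hilbert schemes of K3 surfaces, because of the exceptional divisor. It holds after a deformation.

\begin{thmC}
For every $g\geq2$ there is an $18$-dimensional family $(X_t)_{t\in D}$ of projective deformations of the Hilbert scheme of $g$ points on a K3 surface, with a free group $\Gamma$ acting on every $X_t$ and satisfying {\rm (H)}, such that for $t$ outside countably many proper real analytic subsets of $D$,
\begin{enumerate}[\rm (1)]
\item every $\Gamma$-orbit in $X_t$ is Zariski dense;
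\item $\vol$ is the only $\Gamma$-invariant probability measure on $X_t$;
\item the conclusions of Theorems {\rm A(3)} and {\rm B(2)} hold.
\end{enumerate}
\end{thmC}

\subsection{Splittings and holonomy}\label{par:intro_holonomy}

\subsubsection{The algebra of splittings}
Let $\CC$ be the countable set of classes $\ell$ attached to the parabolic elements of $\Gamma$. Let $X^\circ_\ell$ be the union of the smooth fibers of $p_\ell$ over smooth points of $B_\ell$, and set $F_\ell=\ker Dp_\ell$ on $X_\ell^\circ$. For $\ell\neq\ell'$ we have $TX=F_\ell\oplus F_{\ell'}$ at a general point. The involution
\begin{equation}
h_{\ell\ell'}=\Id_{F_\ell}\oplus(-\Id_{F_{\ell'}})
\end{equation}
is a rational section of the Lie algebra bundle $\symp(TX)$. We write $\h$ for the Lie algebra over the field $\C(X)$ generated by all the $h_{\ell\ell'}$.

\subsubsection{Holonomy factors}
Contracting the curves that are vertical for every $p_\ell$ gives a birational morphism $\pi\colon X\to X_0$, and $X_0$ carries singular Ricci-flat metrics. We shall see in \S\ref{par:structure} that there are two cases. Either these metrics are flat, and we say that $(X,\Gamma)$ is of {\bf Kummer type}. Or the tangent bundle of $X_0^\reg$ splits locally as $V_1\oplus\cdots\oplus V_s$, with restricted holonomy $\Sp(d)^s$ and $sd=g$. The $V_i$ are the {\bf holonomy factors}. If no curve is contracted, then $X_0=X$ and $s=1$.

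\begin{thmD}
Let $\Gamma$ satisfy {\rm (H)} and assume that $(X,\Gamma)$ is not of Kummer type. There is a dense Zariski open subset $X'\subset X$ such that
\begin{enumerate}[\rm (1)]
\item $\h(x)=\symp(V_1(x))\oplus\cdots\oplus\symp(V_s(x))$ for every $x\in X'$;
\item if a periodic subvariety meets $X'$, its general tangent space is a sum of holonomy factors.
\end{enumerate}
In particular, when $s=1$ the orbit of every point of $X'$ is finite or Zariski dense.
\end{thmD}

\subsection{Earlier results}

\subsubsection{}
For surfaces, Cantat and Dujardin developed the theory of non-elementary groups with parabolic elements in \cite{CD1,CD2,CD3}. Theorem~A with $g=1$ is contained in \cite{CD3}, and the analogues of Theorem~C(1) and (2) for Wehler surfaces come from \cite{CD1,CD2}. We borrow from \cite{CD3} the idea of playing the twist of a parabolic map against Ledrappier's invariance principle.

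When $g\geq2$, that idea alone only gives $\lambda_1>0$ for the volume, and there are two further difficulties. The twists might generate a subgroup of the symplectic group that allows zero exponents. Moreover, a singular invariant measure might be carried by the locus where the twist degenerates, which is only real analytic. Theorem~D is used to overcome both.

\subsubsection{}
In arbitrary dimension, Amerik and Verbitsky proved that $\Gamma$ is ergodic for the volume \cite{AV}, and Amerik and Cantat constructed many finite orbits for subgroups of $\Gamma$ \cite[\S6.2]{AC}. Dolce and Tropeano showed that finite orbits are not Zariski dense if one of the fibrations is not isotrivial \cite{DT}. Under their hypothesis and for $s=1$, Theorem~D shows that every point outside a proper algebraic subset has a Zariski dense orbit.

\subsubsection{}
DeWitt and Dolgopyat used pseudodifferential operators to prove spectral gaps for random diffeomorphisms that expand covectors on average \cite{DD}. Our proof of Theorem~B is also microlocal, but it only involves invariant measures on the cosphere bundle and needs no expansion. Ricci-flat metrics were applied to the dynamics of automorphisms by Filip and Tosatti \cite{FT}.

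We do not know whether Zariski dense \emph{stationary} measures are invariant when $g\geq2$, and we prove nothing about groups without parabolic elements.

\subsection{Strategy of proof}
The algebra $\h$ defines a $\Gamma$-invariant subsheaf of $\End(TX)$. Invariance forces its degree to vanish, so it is parallel for the Ricci-flat metric. This gives Theorem~D (Section~\ref{sec:holonomy}). By recurrence, every measurable invariant structure is preserved by the nilpotent endomorphisms that describe the twists. When two twists are non-degenerate, the real Lie algebra they generate contains $h_{\ell\ell'}$. So measurable invariant structures are controlled by the holonomy (Section~\ref{sec:measures}). Theorems~A and~B follow in Section~\ref{sec:AB}, with the help of a simplicity criterion proved in the Appendix. Theorem~C is reduced in Section~\ref{sec:examples} to a theorem of Verbitsky on trianalytic subvarieties.

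\section{Fibrations and twists}

\summary{This section collects the properties of a single parabolic element, in cohomology and in Betti coordinates.}

For each $\ell\in\CC$ we fix a parabolic element $f_\ell\in\Gamma$ that acts unipotently on $H^2(X;\Z)$ and translates the smooth fibers of $p_\ell$; see \cite[\S1.1]{AC}. Let $\Pi\subset\NS(X;\R)$ be the span of $\CC$.

\subsection{Cohomology}
If $\alpha$ is an ample class, there are a class $v$ and a constant $c>0$ such that
\begin{equation}\label{eq:unipotent}
(f_\ell^n)^*\alpha=\alpha+nv+cn^2\ell\qquad(n\in\Z).
\end{equation}
Hence a class fixed by $\Gamma$ is $q$-orthogonal to $\Pi$. The Fujiki relation $\int\beta^{2g}=c_Xq(\beta)^g$ then gives
\begin{equation}\label{eq:degree}
\beta\cdot\alpha^{2g-1}=0\qquad\text{if $\beta$ is fixed by $\Gamma$ and $\alpha\in\Pi$.}
\end{equation}
It also gives $(\ell+\ell')^{2g}>0$ for $\ell\neq\ell'$ in $\CC$. So $(p_\ell,p_{\ell'})$ is generically finite, and $TX=F_\ell\oplus F_{\ell'}$ on a dense Zariski open set.

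We denote by $\overline X$ the complex conjugate manifold, on which $\Gamma$ also acts holomorphically.

\begin{lem}\label{lem:half}
Let $Y$ be a product of copies of $X$ and $\overline X$, with the diagonal action of $\Gamma$, and let $p$ be the product of the corresponding copies of $p_\ell$. If $W\subset Y$ is a periodic subvariety, then $2\dim p(W)\leq\dim W$.
\end{lem}

\begin{proof}
Summing over the factors, we get \eqref{eq:unipotent} on $Y$, with $\alpha$ ample and $\ell$ the pull-back by $p$ of an ample class. Replace $f_\ell$ by an iterate that preserves $W$, and let $w=\dim W$. Applying $(f_\ell^n)^*$ gives
$$
(\alpha-cn^2\ell)^w\cdot W=(\alpha+nv)^w\cdot W .
$$
As a polynomial in $n$, the left side has degree $2\dim p(W)$ and the right side has degree at most $w$.
\end{proof}

\subsection{The twist}\label{par:twist}
Above a small open set $U$ of regular values of $p_\ell$, Betti coordinates identify $X$ with $U\times\R^{2g}/\Z^{2g}$ and $f_\ell$ with
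$$
(u,y)\mapsto(u,y+t_\ell(u)),
$$
where $t_\ell$ is real analytic \cite[\S1.2]{AC}. The sets $U\times\{y\}$ are complex submanifolds. So these coordinates trivialize $TX$ along each fiber as a complex vector bundle. In this trivialization
\begin{equation}\label{eq:twist}
Df_\ell^n=\Id+nN_\ell=\exp(nN_\ell),\qquad N_\ell=Dt_\ell\circ Dp_\ell .
\end{equation}
The {\bf twist} $N_\ell(x)$ is a complex linear endomorphism of $T_xX$ which kills $F_\ell(x)$ and has its image in $F_\ell(x)$. We use two known facts.
\begin{enumerate}[\rm (T1)]
\item The map $t_\ell$ has rank $2g$ outside a nowhere dense real analytic subset of $U$ \cite[Theorem A]{AC}. Thus $\im N_\ell=F_\ell$ almost everywhere for $\vol$.
\item The points that are not isolated in their fiber of $t_\ell$ form a Zariski closed subset of the set of regular values. This is Gao's theorem on degeneracy loci \cite{Gao}; see \cite{GZ} for this formulation. By (T1), it is a proper subset.
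\end{enumerate}

\subsection{Recurrence}
By a {\bf tensor bundle} we mean a bundle associated to $TX$ by a representation of the real algebraic group $\GL_{2g}(\C)$. Endomorphisms of $T_xX$ act on its fibers through the derived representation.

\begin{lem}\label{lem:recurrence}
Let $m$ be a finite $f_\ell$-invariant measure on the bundle of real subspaces of a tensor bundle. For $m$-almost every $(x,L)$ with $x\in X_\ell^\circ$, the subspace $L$ is stable under $N_\ell(x)$.
\end{lem}

\begin{proof}
The orbit of $(x,L)$ stays above one fiber, where it is $(f_\ell^nx,\exp(nN_\ell)L)$. The Pl\"ucker coordinates of $\exp(tN_\ell)L$ are polynomial in $t$. So this subspace converges as $t\to+\infty$, and the limit is fixed by $\exp(\R N_\ell)$. By Poincar\'e recurrence, $L$ is almost surely equal to the limit.
\end{proof}

\section{Holonomy}\label{sec:holonomy}

\summary{We prove Theorem~D, and we show that the relative position of the spaces $F_\ell(x)$ varies with $x$.}

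\subsection{The contraction}\label{par:structure}
Choose finitely many classes of $\CC$ that span $\Pi$, and let $\alpha$ be their sum. Let $\pi\colon X\to X_0$ be the Stein factorization of the product of their fibrations. It is birational, and it contracts exactly the curves on which $\Pi$ vanishes. Therefore $\Gamma$ acts on $X_0$, every $p_\ell$ factors through $X_0$, and $\alpha$ descends to an ample rational class. Since $K_X$ is trivial, $X_0$ has canonical singularities and trivial canonical bundle.

\begin{thm}[\cite{EGZ,Dr,GGK,HP}]\label{thm:BB}
Let $X_0$ be a projective variety with canonical singularities and trivial canonical bundle. Every ample class $\alpha$ contains a unique singular Ricci-flat K\"ahler metric $\omega_\alpha$, which is smooth on $X_0^\reg$. Moreover,
\begin{enumerate}[\rm (a)]
\item there is a finite cover $\rho\colon A\times Y_1\times\cdots\times Y_s\to X_0$, \'etale over $X_0^\reg$, where $A$ is an abelian variety and $H^1(Y_i,\mathcal O)=0$, such that each $\rho^*\omega_\alpha$ is the product of a flat metric on $A$ and of metrics with holonomy $\SU(n_i)$ or $\Sp(n_i/2)$ on the $Y_i^\reg$, where $n_i=\dim Y_i\geq2$;
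\item holomorphic tensors on $X_0^\reg$ are parallel, and the reflexive sheaf $\End(T_{X_0})$ is polystable with respect to $\alpha$.
\end{enumerate}
\end{thm}

In our situation $\sigma$ is parallel. It is therefore a sum of symplectic forms on the factors, and $\SU(n_i)$ cannot occur with $n_i\geq3$. The full holonomy group of $X_0^\reg$ preserves the flat factor and permutes the others. The sum of the components of $\sigma$ over one orbit of factors is a holomorphic $2$-form on $X_0^\reg$. It extends to $X$ by \cite{GKKP}, so it is a multiple of $\sigma$. Hence there is a single orbit.

This gives the two cases of \S\ref{par:intro_holonomy}. Either the cover is $A$, which is the Kummer type. Or $A$ is a point, the $Y_i$ have the same dimension $2d$, and monodromy permutes the factors $V_i=\rho_*TY_i$ transitively. In the rest of this section we are in the second case.

\subsection{Proof of Theorem D}

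\subsubsection{}
Since $H^1(Y_i,\mathcal O)=0$, every line bundle on $\prod Y_i$ is an exterior product. Apply this to the pull-back of a very ample bundle on $B_\ell$. Its factors are globally generated, so the Stein factorization of $\prod Y_i\to B_\ell$ is a product of fibrations of the $Y_i$. Thus $F_\ell=\bigoplus_i(F_\ell\cap V_i)$ at a general point $x$, and
\begin{equation}\label{eq:inclusion}
\h(x)\subset\symp(V_1(x))\oplus\cdots\oplus\symp(V_s(x)).
\end{equation}
Each projection of $\h(x)$ is non-zero, because $h_{\ell\ell'}$ is invertible.

\subsubsection{}
View $\h$ as a saturated subsheaf of $\End(TX)$. The group $\Gamma$ permutes the $h_{\ell\ell'}$, so it preserves this sheaf and fixes $c_1(\h)$. By \eqref{eq:degree}, $c_1(\h)\cdot\alpha^{2g-1}=0$. The corresponding saturated subsheaf of $\End(T_{X_0})$ has first Chern class $\pi_*c_1(\h)$, so it has degree $0$. By polystability it is a direct summand. A projector onto it is a holomorphic tensor, hence is parallel.

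Therefore $\h(x)$ is stable under the holonomy group, and so it is an ideal of the right side of \eqref{eq:inclusion}. An ideal that projects non-trivially to each simple factor is everything.

Choose a finite set $\CC_0\subset\CC$ whose involutions generate $\h$. Let $X'$ be a dense Zariski open set on which $\pi$ is an isomorphism, the fibrations of $\CC_0$ are smooth and pairwise transverse, and their involutions generate $\bigoplus\symp(V_i(x))$ at every point. Assertion (1) holds on $X'$.

\subsubsection{}\label{par:adapted}
Let $W$ be a periodic subvariety that meets $X'$, and let $x$ be a general point of $W$. By Lemma~\ref{lem:half}, $T_xW\cap F_\ell$ has at least half the dimension of $T_xW$ for each $\ell\in\CC_0$. By transversality,
$$
T_xW=(T_xW\cap F_\ell)\oplus(T_xW\cap F_{\ell'})
$$
for $\ell\neq\ell'$ in $\CC_0$. So $T_xW$ is an $\h(x)$-submodule of $T_xX$. The $V_i(x)$ are irreducible and pairwise non-isomorphic, and Assertion (2) follows.

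If $x\in X'$ has an infinite orbit, the Zariski closure of the orbit has a periodic component of positive dimension through $x$. When $s=1$, this component is $X$. \qed

\subsection{Traces}
A {\bf word} is a finite product of involutions $h_{\ell\ell'}$. Its trace is a rational function on $X$.

\begin{lem}\label{lem:traces}
Some word has a non-constant trace.
\end{lem}

\begin{proof}
Suppose that all traces are constant, and let $\mathcal A$ be the $\C$-span of the words. The $\C(X)$-span of $\mathcal A$ has general fiber $\bigoplus\End(V_i(x))$, on which the trace form is non-degenerate. Choose a basis of it made of words. The coordinates of any word in this basis solve an invertible linear system with constant coefficients. Hence $\mathcal A$ is finite dimensional over $\C$.

The union of the polar divisors of the elements of $\mathcal A$ is then a $\Gamma$-invariant divisor. By \eqref{eq:degree}, $\pi$ maps it to a set of codimension at least $2$. So $h_{\ell\ell'}$ is holomorphic on $X_0^\reg$. It is thus parallel, and by Schur's lemma it is scalar on $V_1$. But it is invertible and has trace zero on $V_1$, a contradiction.
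\end{proof}

\section{Invariant measures}\label{sec:measures}

\summary{Here $(X,\Gamma)$ is not of Kummer type and $\nu$ is an ergodic invariant probability measure with Zariski dense support. We show that the twists generate the holonomy algebra at $\nu$-almost every point.}

\subsection{Algebraic subsets}\label{par:diffuse}
The measure $\nu$ vanishes on proper algebraic subsets, whether or not $(X,\Gamma)$ is of Kummer type. Indeed, take an irreducible subvariety of positive measure and minimal dimension. Its distinct translates have equal measures and negligible intersections, so there are finitely many of them. Their union carries $\nu$ by ergodicity, so the subvariety is $X$.

\subsection{Non-degeneracy of the twists}

\begin{pro}\label{pro:nondeg}
Let $k$ be the smallest dimension of a real analytic, locally closed submanifold of positive $\nu$-measure. There is a measurable field $E$ of real $k$-planes such that, $\nu$-almost everywhere and for all $\ell\neq\ell'$ in $\CC$,
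\begin{enumerate}[\rm (1)]
\item $E$ is stable under $h_{\ell\ell'}$;
\item $E+iE=TX$;
\item $\im N_\ell=F_\ell$.
\end{enumerate}
\end{pro}

\begin{proof}
Let $M$ be such a submanifold of dimension $k$. A nowhere dense analytic subset of an open part of $M$ is a countable union of submanifolds of smaller dimension, so it is negligible. By ergodicity the translates of $M$ cover almost all of $X$, and by this remark two of them have the same germ at almost every common point. We obtain an equivariant family of germs $M_x$, and we set $E(x)=T_xM_x$. Lemma~\ref{lem:recurrence} gives
\begin{equation}\label{eq:NE}
N_\ell(E)\subset E\cap F_\ell .
\end{equation}

For almost every $x$, the maps $p_\ell$ and $t_\ell\circ p_\ell$ have constant rank on $M_x$. So $p_\ell(M_x)$ is a germ of submanifold on which $t_\ell$ has constant rank. By (T2) and \S\ref{par:diffuse}, $p_\ell(x)$ is isolated in its fiber of $t_\ell$. Hence $t_\ell$ is an immersion on $p_\ell(M_x)$, that is, the kernel of $N_\ell$ on $E$ is $E\cap F_\ell$. With \eqref{eq:NE} this gives $k\leq2\dim_\R(E\cap F_\ell)$. The same holds for $\ell'$, and $F_\ell\cap F_{\ell'}=0$ almost everywhere. So these inequalities are equalities, and
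\begin{equation}\label{eq:Esplit}
E=(E\cap F_\ell)\oplus(E\cap F_{\ell'}),\qquad N_\ell(E)=E\cap F_\ell .
\end{equation}
This proves (1).

By (1) and Theorem~D, $E+iE$ is a sum of holonomy factors. Suppose that a factor is missing on a set of positive measure. Then there are a small connected open subset $M'\subset M\cap X'$ and an index $j$ such that $TM'\subset\bigoplus_{i\neq j}V_i$ on a subset of positive measure. This is an analytic condition, so it holds on all of $M'$. A lift of $M'$ to $\prod Y_i$ then lies in a fiber of the projection to $Y_j$. So $M'$ is contained in a proper algebraic subset, contradicting \S\ref{par:diffuse}. This proves (2).

By (2) and \eqref{eq:Esplit}, $N_\ell(E)$ spans $F_\ell$ over $\C$, which gives (3).
\end{proof}

\subsection{The Lie algebra of the twists}
Let $\g(x)\subset\End(T_xX)$ be the \emph{real} Lie algebra generated by the $N_\ell(x)$, $\ell\in\CC$.

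\begin{pro}\label{pro:lie}
\begin{enumerate}[\rm (1)]
\item For $\nu$-almost every $x$, the algebra $\g(x)$ contains all the $h_{\ell\ell'}(x)$, and $\g(x)+i\g(x)=\h(x)$.
\item If $\nu=\vol$, then $\g(x)$ projects onto each $\symp(V_j(x))$ for almost every $x$.
\end{enumerate}
\end{pro}

\begin{proof}
By Proposition~\ref{pro:nondeg}, $N_\ell\colon F_{\ell'}\to F_\ell$ and $N_{\ell'}\colon F_\ell\to F_{\ell'}$ are isomorphisms. Identify $F_{\ell'}$ with $F_\ell$ by the first one. Then
$$
N_\ell=\begin{pmatrix}0&1\\0&0\end{pmatrix},\qquad
N_{\ell'}=\begin{pmatrix}0&0\\a&0\end{pmatrix}
$$
with $a$ invertible. Set $H_j=\mathrm{diag}(a^j,-a^j)$. We have
$$
[N_\ell,N_{\ell'}]=H_1,\qquad [[H_j,N_\ell],N_{\ell'}]=2H_{j+1}.
$$
The real characteristic polynomial of $a$ expresses the identity as a real linear combination of the $a^j$ with $j\geq1$. Hence $h_{\ell\ell'}=H_0$ lies in $\g(x)$, and $\g+i\g\supset\h$.

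The group $\Gamma$ permutes the $V_j$, since they are the irreducible submodules of $\h$, and it preserves the line $\C\sigma$. By Lemma~\ref{lem:recurrence}, the nilpotent endomorphism $N_\ell$ preserves each $V_j$ and kills $\sigma$. Thus $\g\subset\h$, and (1) follows.

By (1), the projection of $\g(x)$ to the simple algebra $\symp(V_j)$ is either everything or a real form. The standard representation of a real form of $\symp_{2d}(\C)$ is isomorphic to its conjugate. So in the second case the trace on $V_j$ of every word is real at $x$. If this happens on a set of positive volume, these locally defined holomorphic functions are constant. Monodromy is transitive on the factors, so all words have constant trace on $TX$. This contradicts Lemma~\ref{lem:traces}.
\end{proof}

\section{Proof of Theorems A and B}\label{sec:AB}

\summary{We combine Section~\ref{sec:measures} with the criterion of the Appendix, and then with microlocal defect measures.}

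\subsection{Ergodicity}\label{par:ergodic}
The diagonal action on $(X^k,\vol^k)$ is ergodic; for $k=1$ this is due to \cite{AV}. Indeed, expand an invariant $L^2$ function in Fourier series along the fibers of $p_\ell\times\cdots\times p_\ell$. The coefficient of index $(n_1,\ldots,n_k)\neq0$ vanishes wherever $\sum_j\langle n_j,t_\ell(u_j)\rangle\notin\Z$, which is almost everywhere by (T1). So the function factors through $B_\ell^k$, and likewise through $B_{\ell'}^k$. Since $(p_\ell,p_{\ell'})$ is surjective and generically finite, the function is constant.

\subsection{Proof of Theorem A}

\subsubsection{The Kummer type}
Let $\alpha$ be as in \S\ref{par:structure} and let $\gamma\in\Gamma$. By uniqueness $\gamma^*\omega_\alpha=\omega_{\gamma^*\alpha}$. This metric and $\omega_\alpha$ both lift to constant forms on $A$. So the characteristic polynomial of the first relative to the second is proportional to
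$$
(\gamma^*\alpha-t\alpha)^{2g}=c_X\,q(\gamma^*\alpha-t\alpha)^g .
$$
Its roots are $e^{\pm R(\gamma)}$, where $R(\gamma)$ is the hyperbolic distance from $\alpha$ to $\gamma^*\alpha$. Thus the singular values of $D\gamma$ for $\omega_\alpha$ are $e^{\pm R(\gamma)/2}$, each with multiplicity $g$.

Since $\Gamma$ is non-elementary, $R(w_n)/n$ has a positive limit $\lambda$ almost surely \cite{Fu}. By \S\ref{par:diffuse}, a typical random orbit returns infinitely often to a compact set on which $\omega_\alpha$ is a smooth metric. So the exponents are $\pm\lambda/2$, each with multiplicity $g$.

\subsubsection{The other cases}
The pairs $(x,V)$, where $V$ is one of the $V_j(x)$, form a finite measure preserving extension of $(X,\nu)$. Fix one of its ergodic components, and let $\chi_1\geq\cdots\geq\chi_{2d}$ be the exponents of the tautological bundle $V$. The form $\sigma$ is non-degenerate on $V$ and pairs Oseledets spaces with opposite exponents. So $V$ has a symplectic basis $e_{\pm1},\ldots,e_{\pm d}$ of Oseledets vectors, where $e_{\pm j}$ has exponent $\pm\chi_j$.

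For $1\leq j\leq d$, let $E_j\subset\Lambda^jV$ be the span of the products of $j$ pairwise $\sigma$-orthogonal vectors. It is an irreducible representation of $\symp(V)$. Let $G(x)$ be the connected group generated by $\exp\g(x)$. By Proposition~\ref{pro:lie}(1), $G(x)$ is irreducible on $E_j$. By Lemma~\ref{lem:recurrence}, it satisfies Condition (c) of Proposition~\ref{pro:simple}.

The element $\exp(h_{\ell\ell'})\in G(x)$ is proximal on $E_d$, with dominant line $\Lambda^d(F_\ell\cap V)$. So the top exponent of $E_d$ is simple, by Proposition~\ref{pro:simple}. If $\chi_d$ were $0$, both $e_1\wedge\cdots\wedge e_{d-1}\wedge e_{\pm d}$ would realize this exponent. Hence $\chi_d>0$, which proves Assertion (1).

If $\nu=\vol$, Proposition~\ref{pro:lie}(2) shows that $G(x)$ acts on $V$ as the full complex symplectic group. So it has a proximal element on every $E_j$, and every $E_j$ has a simple top exponent. Comparing $e_1\wedge\cdots\wedge e_j$ with $e_1\wedge\cdots\wedge e_{j-1}\wedge e_{j+1}$ gives $\chi_j>\chi_{j+1}$ for $j<d$. Each of the $s$ factors therefore has a simple spectrum. This proves Assertions (2) and (3). \qed

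\subsection{Proof of Theorem B}

\subsubsection{}\label{par:defect}
Let $(u_j)$ be a bounded sequence in $L^2_0(X^k)$ with $\Vert u_j\circ\gamma-u_j\Vert\to0$ for all $\gamma$. By \S\ref{par:ergodic} it tends weakly to $0$. By \cite{Ge}, after extraction there is a finite positive measure $m$ on the cosphere bundle of $X^k$ such that
$$
\langle Pu_j,u_j\rangle\to\int\mathrm{symb}(P)\,dm
$$
for every classical pseudodifferential operator $P$ of order $0$, with principal symbol $\mathrm{symb}(P)$. In particular, $m$ projects to the limit of the measures $\vert u_j\vert^2\vol^k$.

Conjugation by $\gamma$ acts on principal symbols through the cotangent lift of $\gamma$, so $m$ is $\Gamma$-invariant. Apply Lemma~\ref{lem:recurrence} to each factor. For $m$-almost every $(x_1,\xi_1,\ldots,x_k,\xi_k)$ we get
\begin{equation}\label{eq:kill}
\xi_i\circ N_\ell(x_i)=0\qquad\text{whenever }x_i\in X^\circ_\ell .
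\end{equation}
Let $X^*$ be the set of points where $\im N_\ell+\im N_{\ell'}=TX$, for two fixed classes $\ell\neq\ell'$. The $\xi_i$ are not all zero, so \eqref{eq:kill} shows that $m$ vanishes above $(X^*)^k$.

\subsubsection{}
For Assertion (1), take $k=1$ and $u_j=\mathbf 1_{A_j}-\vol(A_j)$. The projection of $m$ is bounded by $\vol$, and $\vol(X^*)=1$ by (T1). So $m=0$ for every extracted subsequence, and $\Vert u_j\Vert\to0$.

\subsubsection{}
Assume that $X$ is the only periodic subvariety. Then $\pi$ is an isomorphism, and every ergodic invariant measure has Zariski dense support. By Proposition~\ref{pro:nondeg} and ergodic decomposition, $X^*$ has full measure for every invariant measure. So $m=0$ for every sequence as in \S\ref{par:defect}. This is the spectral gap.

Let $P_\mu u=\sum\mu(\gamma)\,u\circ\gamma$ act on $L^2_0(X^2)$. If its spectral radius were $1$, it would have approximate unit eigenvectors $u_j$ for an eigenvalue $\zeta$ of modulus $1$. Then
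$$
\sum_\gamma\mu(\gamma)\Vert u_j\circ\gamma-\zeta u_j\Vert^2=2-2\,\mathrm{Re}\langle P_\mu u_j,\zeta u_j\rangle\to0,
$$
and the vectors $u_j\otimes\overline{u_j}$ would contradict the spectral gap on $X^4$. So $\Vert P_\mu^n\Vert\leq C\theta^n$ with $\theta<1$. The expectation in Assertion (2) equals $\int P_\mu^n(\varphi\otimes\overline\varphi)\cdot(\psi\otimes\overline\psi)\,d\vol^2$, and the estimate follows. \qed

\section{Uniquely ergodic examples}\label{sec:examples}

\summary{We deform the Hilbert scheme of a Wehler surface and prove Theorem~C.}

\subsection{The family}
Let $S\subset\P^1\times\P^1\times\P^1$ be a very general surface of degree $(2,2,2)$. We use the following facts from \cite[\S2]{CD1}. The Picard number of $S$ is $3$, and its three projections to $\P^1\times\P^1$ are finite double covers. The group $\Aut(S)$ is the free product of the three covering involutions, and the product of two distinct ones is parabolic. The only periodic subvariety of $S$ is $S$.

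Let $\Gamma\subset\Aut(S)$ be the subgroup of words of even length, which is free of rank $2$. It satisfies (H), with $\Pi=\NS(S;\R)$. It acts on the Hilbert scheme $S^{[g]}$, whose second cohomology is $H^2(S)\oplus\R\delta$, and it fixes the $20$-dimensional space $\Pi^\perp$ pointwise.

Let $(X_t)_{t\in D}$ be the part of the Kuranishi family of $S^{[g]}$ on which $\Pi$ remains of type $(1,1)$. By the local Torelli theorem, the period $t\mapsto[\sigma_t]$ identifies $D$ with a small ball in the quadric of $\P(\Pi^\perp\otimes\C)$. The two generators of $\Gamma$ extend to the Kuranishi family and fix $D$ pointwise. So, after shrinking $D$, the group $\Gamma$ acts on every $X_t$ and satisfies (H).

\subsection{Periodic subvarieties}

\begin{lem}\label{lem:diagonal}
Every periodic subvariety $W\subset S^n$ is defined by equations of the form $x_i=x_j$.
\end{lem}

\begin{proof}
Two of the elliptic fibrations of $S$ give a finite map $S\to\P^1\times\P^1$. So Lemma~\ref{lem:half} is an equality for both of them, and every periodic subvariety of a power of $S$ has even dimension.

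Let $I$ be a maximal set of indices such that $W\to S^I$ is dominant. For $j\notin I$, the image $W'$ of $W$ in $S^I\times S$ is a proper periodic subvariety. By parity it is generically finite over $S^I$. The branch divisor of the normalization of $S^I$ in $\C(W')$ has periodic components, so it is empty, again by parity. Since $S^I$ is smooth and simply connected, $W'$ is the graph of a rational map $\phi\colon S^I\dashrightarrow S$.

The closure of the image of $\phi$ is periodic, so $\phi$ is dominant. The form $\phi^*\sigma_S$ is a non-zero combination of the symplectic forms of the factors, and its square is zero. So it involves a single factor, and $\phi$ depends on a single variable $x_i$. The previous argument, applied to the second projection of its graph in $S\times S$, shows that $\phi$ is birational. It is thus an automorphism of $S$ that commutes with a subgroup of finite index of $\Aut(S)$. Hence $\phi=\Id$ and $x_j=x_i$.
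\end{proof}

\begin{pro}\label{pro:nosub}
For very general $t\in D$, the only periodic subvariety of $X_t$ is $X_t$.
\end{pro}

\begin{proof}
Let $c$ be a non-zero integral homology class of degree $2w$, with $w<2g$. The relative space of cycles of class $c$ is proper over $D$, because these cycles have locally bounded volume. So the parameters $t$ for which $c$ is the class of a $\Gamma$-invariant effective cycle $W_t$ form a closed analytic subset of $D$. There are countably many classes $c$, so it suffices to show that this subset is not $D$. Suppose that it is, and set $\Phi(\beta)=\int_c\beta^w$.

\smallskip
\emph{First step.} Consider the cycle on $S^{[g]}$. By Lemma~\ref{lem:diagonal}, the Hilbert--Chow morphism maps each of its components onto the image of a diagonal $S^k\subset S^g$, with $2\leq2k\leq w$. For $\beta\in H^2(S)$, this component contributes $0$ to $\Phi(\beta)$ if $2k<w$, and a constant multiple of $q(\beta)^k$ if $2k=w$.

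For very general $t$ we have $\NS(X_t;\R)=\Pi$, and $\Phi$ is positive on the ample cone of $X_t$. Hence $w=2k$ is even and positive, and $\Phi=Cq^k$ on $H^2(S)$ with $C>0$.

\smallskip
\emph{Second step.} For every $t$, the class $c$ is that of a cycle of dimension $2k$. So $\int_c\sigma_t^j\beta^{2k-j}=0$ for $j>k$ and every $\beta$. Thus $\Phi$ vanishes to order at least $k$ along an open part of the irreducible quadric of $\Pi^\perp\otimes\C$. It follows that $\Phi=C'q^k$ on $\Pi^\perp$. Evaluating on $\Pi^\perp\cap H^2(S)$ gives $C'=C$.

\smallskip
\emph{Third step.} Take $t$ very general and $\alpha\in\Pi$ ample. Consider a hyperk\"ahler structure on $X_t$ with $[\omega_I]=\alpha$. The classes $[\omega_J]$ and $[\omega_K]$ span the plane of $\mathrm{Re}\,\sigma_t$ and $\mathrm{Im}\,\sigma_t$ in $\Pi^\perp$, and they have the same square as $\alpha$. The first two steps give
$$
\int_{W_t}\omega_J^{2k}=\int_{W_t}\omega_I^{2k}.
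$$
This is the case of equality in Wirtinger's inequality. As in \cite{V1}, it follows that the components of $W_t$ are trianalytic, and that $c$ is invariant under the group $\SU(2)$ of this structure.

The algebra $\mathfrak{so}(H^2(X_t;\R))=\Lambda^2H^2(X_t;\R)$ acts on the cohomology, and the Lie algebra of this $\SU(2)$ is $\Lambda^2\langle\omega_I,\omega_J,\omega_K\rangle$ \cite{V2,LL}. Letting $\alpha$ and $t$ vary, we see that $\Pi\wedge\Pi^\perp$ kills $c$. This subspace generates $\mathfrak{so}(H^2)$. So $c$ is $\SU(2)$-invariant for \emph{every} hyperk\"ahler metric on $X_t$, and by the same Wirtinger argument the components of $W_t$ are trianalytic for all these metrics.

Such subvarieties are called absolutely trianalytic. By Verbitsky's theorem, a deformation of $S^{[g]}$ has none of positive dimension and codimension (\cite{V3} and \cite[Theorem 1.9]{SV}). This is a contradiction.
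\end{proof}

\subsection{Conclusion}
Proposition~\ref{pro:nosub} gives Assertion (1) of Theorem~C. It also shows that $\pi$ is an isomorphism, so Assertion (3) follows from Theorems~A and~B. For Assertion (2) we use the next statement.

\begin{pro}\label{pro:unique}
Let $\Gamma\subset\Aut(X)$ satisfy {\rm (H)}. If $X$ is the only periodic subvariety and $X$ is not birational to $\overline X$, then $\vol$ is the only $\Gamma$-invariant probability measure.
\end{pro}

\begin{proof}
Let $\nu$ be ergodic and invariant. Its support is Zariski dense, and $s=1$. Let $E$ be given by Proposition~\ref{pro:nondeg}. The complex subspace $E\cap iE$ is $\h$-stable, so $E$ is either $TX$ or a real form of $TX$.

\smallskip
Suppose that $E=TX$. Then $\nu$ vanishes on real analytic subsets of positive codimension. By (T1), $f_\ell$ is a minimal translation on almost every fiber, so the conditional measures of $\nu$ along $p_\ell$ are Haar measures. The map $p_{\ell'}$ is generically finite on almost every such fiber, so $(p_{\ell'})_*\nu$ is absolutely continuous. The conditional measures along $p_{\ell'}$ are Haar measures too. Hence $\nu$ is absolutely continuous, and $\nu=\vol$ by \S\ref{par:ergodic}.

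\smallskip
Suppose that $E$ is a real form. Words preserve $E$, so their traces are real almost everywhere. Let $\tau$ be a non-constant trace (Lemma~\ref{lem:traces}). The non-zero rational function $\tau(x)-\overline{\tau(y)}$ on $X\times\overline X$ vanishes at $(x,x)$ for $\nu$-almost every $x$. So the diagonal copy of the support of $\nu$ is not Zariski dense in $X\times\overline X$.

Let $W$ be a component of its Zariski closure. It is periodic, so it maps onto both factors. As in \S\ref{par:adapted}, Lemma~\ref{lem:half} shows that its general tangent space is stable under the pairs $(h_{\ell\ell'}(x),h_{\ell\ell'}(y))$, for $\ell\neq\ell'$ in $\CC_0$. So $TW\cap(T_xX\times0)$ is $\h(x)$-stable. It is not $T_xX$, because $W$ is a proper subvariety that dominates $\overline X$. Hence it is $0$. By symmetry, both projections of $W$ are generically finite. Their branch divisors have periodic components, so they are empty. Since $X$ is simply connected, both projections are birational, contrary to the hypothesis.
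\end{proof}

A birational map between hyperk\"ahler manifolds induces an isomorphism of Hodge structures on $H^2$ \cite{Hu}. So if $X_t$ is birational to $\overline{X_t}$, then $a(\sigma_t)\in\C\overline{\sigma_t}$ for some $a\in\GL(H^2(X_t;\Z))$. For each $a$ this defines a proper real analytic subset of $D$, because the period map is holomorphic and not constant. Removing these subsets completes the proof of Theorem~C. \qed

\section{Appendix: a simplicity criterion}

The next criterion is a variant, for cocycles, of a theorem of Guivarc'h and Raugi \cite{GR}. Closely related statements appear in \cite[Appendix C]{EMi} and \cite{BF}. We include a proof of the version used above. A matrix is {\bf proximal} if it has a unique eigenvalue of maximal modulus and this eigenvalue is simple.

\begin{pro}\label{pro:simple}
Let a countable group $\Gamma$ act ergodically on a standard probability space $(\Omega,\nu)$, preserving $\nu$, and linearly on a measurable hermitian vector bundle $E$ over $\Omega$. Let $\mu$ generate $\Gamma$, and assume that the logarithms of the norms of the cocycle and of its inverse are $\mu\times\nu$-integrable. Suppose that for almost every $x$ we are given a connected group $G(x)\subset\GL(E_x)$ such that
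\begin{enumerate}[\rm (a)]
\item $G(x)$ is irreducible;
\item $G(x)$ contains a proximal element;
\item every $\Gamma$-invariant measurable real subbundle of $E^{\otimes i}\otimes\overline E^{\otimes j}$, for $i,j\geq0$, is $G(x)$-stable almost everywhere.
\end{enumerate}
Then the top Lyapunov exponent of $E$ is simple.
\end{pro}

We use two classical results.
\begin{itemize}
\item \emph{The invariance principle} \cite{Le,AvV}. Consider an integrable linear cocycle over a probability preserving map, with all exponents equal. Take an invariant measure of the projectivized cocycle that projects to the measure of the natural extension. Then its conditional measures depend only on the point of the original system.
\item \emph{Barycenters} \cite{BLY}. Let $m$ be a probability measure on $\P^{r-1}(\C)$ that vanishes on hyperplanes. Up to a scalar, there is a unique hermitian metric for which the $m$-average of the orthogonal projectors onto lines is $\Id/r$.
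\end{itemize}

\begin{proof}
Write $\omega=(\gamma_n)_{n\in\Z}$, with past $\omega^-=(\gamma_n)_{n<0}$ and future $\omega^+=(\gamma_n)_{n\geq0}$. The skew product that shifts $\omega$ and sends $x$ to $\gamma_0x$ is ergodic for $\mu^\Z\times\nu$. Oseledets' theorem gives
$$
E_x=E^1(\omega^-,x)\oplus E^<(\omega^+,x),
$$
where $E^1$ is the space of the top exponent. Let $r$ be its dimension.

Choose an invariant measure on $\P(E^1)$ that projects to $\mu^\Z\times\nu$, with conditional measures $m_{\omega,x}$. Apply the invariance principle backwards to $E^1$ and forwards to $E/E^<$. It shows that $m_{\omega,x}$ depends only on $(\omega^-,x)$, and that its image in $\P(E_x/E^<)$ depends only on $(\omega^+,x)$.

\smallskip
\emph{First step.} The average $m_x=\int m_{\omega,x}\,d\omega^-$ satisfies $m_x=\sum\mu(\gamma)\gamma_*m_{\gamma^{-1}x}$. We claim that it vanishes on proper subspaces. Otherwise, let $j$ be the smallest dimension of a subspace that is charged for a set of $x$ of positive measure. Let $b(x)$ be the maximal mass of a $j$-dimensional subspace. We have $b(x)\leq\sum\mu(\gamma)b(\gamma^{-1}x)$. Both sides have the same integral, so they are equal, and $b$ is a positive constant by ergodicity.

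The finite sets $\mathcal L(x)$ of $j$-dimensional subspaces of mass $b$ satisfy $\mathcal L(x)\subset\gamma\mathcal L(\gamma^{-1}x)$ when $\mu(\gamma)>0$. Since $\nu$ is invariant, this is an equality. The product of the Pl\"ucker vectors of the members of $\mathcal L(x)$ spans an invariant line in a symmetric power of $\Lambda^jE$. By (c) and connectedness, $G(x)$ preserves each member of $\mathcal L(x)$. This contradicts (a).

\smallskip
\emph{Second step.} The image of $m_{\omega,x}$ in $\P(E_x/E^<)$ does not depend on $\omega^-$, so it is also the image of $m_x$. By the first step, $m_{\omega,x}$ vanishes on the hyperplanes of $\P(E^1)$. Let $H$ be its barycentric metric. Let $\iota\colon E^1\to E_x$ be the inclusion and $\varpi\colon E_x\to E^1$ the projection along $E^<$, and set
$$
Q^-=\iota H^{-1}\iota^*,\qquad Q^+=\varpi^*H\varpi .
$$
Up to positive scalars, $Q^-$ depends only on $(\omega^-,x)$ and $Q^+$ only on $(\omega^+,x)$. Their product is a multiple of a projector of rank $r$. So $Q=Q^-$ satisfies
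\begin{equation}\label{eq:relation}
r\tr\big((QQ^+)^2\big)=\big(\tr QQ^+\big)^2 .
\end{equation}

\smallskip
\emph{Third step.} Let $\Sigma(x)$ be the smallest real subspace that contains $Q^-\otimes Q^-$ for almost every $\omega^-$. We have $\gamma\Sigma(x)\subset\Sigma(\gamma x)$ when $\mu(\gamma)>0$, with equality because $\nu$ is invariant. By (c), $\Sigma(x)$ is $G(x)$-stable.

Equation \eqref{eq:relation} is linear in $Q\otimes Q$. So for almost every $(\omega,x)$ it holds for $Q=uQ^-u^*$, for every $u\in G(x)$, and then for every $u$ in the closure of $\C\cdot G(x)$. By (b) this closure contains an operator of rank one. Multiplying it on both sides by elements of $G(x)$ and using (a), we find such an operator $u$ that does not vanish on $E^1$ and whose image is not contained in $E^<$. Then $QQ^+$ has rank one and non-zero trace, and \eqref{eq:relation} gives $r=1$.
\end{proof}

\begin{thebibliography}{99}

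\bibitem{AC} E. Amerik and S. Cantat, \emph{Parabolic automorphisms of hyperk\"ahler manifolds: orbits and Betti maps}, arXiv:2502.01149.

\bibitem{AV} E. Amerik and M. Verbitsky, \emph{Parabolic automorphisms of hyperk\"ahler manifolds}, J. Math. Pures Appl. 179 (2023).

\bibitem{AvV} A. Avila and M. Viana, \emph{Extremal Lyapunov exponents: an invariance principle and applications}, Invent. Math. 181 (2010).

\bibitem{BF} U. Bader and A. Furman, \emph{Boundaries, rigidity of representations, and Lyapunov exponents}, Proceedings of the ICM, Seoul, 2014.

\bibitem{BLY} J.-P. Bourguignon, P. Li and S.-T. Yau, \emph{Upper bound for the first eigenvalue of algebraic submanifolds}, Comment. Math. Helv. 69 (1994).

\bibitem{CD1} S. Cantat and R. Dujardin, \emph{Finite orbits for large groups of automorphisms of projective surfaces}, Compos. Math. 160 (2024).

\bibitem{CD2} S. Cantat and R. Dujardin, \emph{Invariant measures for large automorphism groups of projective surfaces}, arXiv:2110.04213.

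\bibitem{CD3} S. Cantat and R. Dujardin, \emph{Hyperbolicity for large automorphism groups of projective surfaces}, arXiv:2211.02418.

\bibitem{DD} J. DeWitt and D. Dolgopyat, \emph{Conservative coexpanding on average diffeomorphisms}, arXiv:2503.06855.

\bibitem{DT} P. Dolce and F. Tropeano, \emph{Isogeny rigidity under algebraic group actions and finite translation orbits}, with an appendix by E. Amerik, arXiv:2611.03606.

\bibitem{Dr} S. Druel, \emph{A decomposition theorem for singular spaces with trivial canonical class of dimension at most five}, Invent. Math. 211 (2018).

\bibitem{EM} P. Engel and M. Mauri, \emph{Hyperk\"ahler SYZ conjecture}, arXiv:2610.12277.

\bibitem{EMi} A. Eskin and M. Mirzakhani, \emph{Invariant and stationary measures for the $\mathrm{SL}(2,\R)$ action on moduli space}, Publ. Math. IH\'ES 127 (2018).

\bibitem{EGZ} P. Eyssidieux, V. Guedj and A. Zeriahi, \emph{Singular K\"ahler--Einstein metrics}, J. Amer. Math. Soc. 22 (2009).

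\bibitem{FT} S. Filip and V. Tosatti, \emph{Kummer rigidity for K3 surface automorphisms via Ricci-flat metrics}, Amer. J. Math. 143 (2021).

\bibitem{Fu} H. Furstenberg, \emph{Noncommuting random products}, Trans. Amer. Math. Soc. 108 (1963).

\bibitem{Gao} Z. Gao, \emph{Generic rank of Betti map and unlikely intersections}, Compos. Math. 156 (2020).

\bibitem{GZ} Z. Gao and S.-W. Zhang, \emph{Heights of Ceresa and Gross--Schoen cycles}, arXiv:2407.01304.

\bibitem{Ge} P. G\'erard, \emph{Microlocal defect measures}, Comm. Partial Differential Equations 16 (1991).

\bibitem{GGK} D. Greb, H. Guenancia and S. Kebekus, \emph{Klt varieties with trivial canonical class: holonomy, differential forms, and fundamental groups}, Geom. Topol. 23 (2019).

\bibitem{GKKP} D. Greb, S. Kebekus, S. Kov\'acs and T. Peternell, \emph{Differential forms on log canonical spaces}, Publ. Math. IH\'ES 114 (2011).

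\bibitem{GR} Y. Guivarc'h and A. Raugi, \emph{Fronti\`ere de Furstenberg, propri\'et\'es de contraction et th\'eor\`emes de convergence}, Z. Wahrsch. Verw. Gebiete 69 (1985).

\bibitem{HP} A. H\"oring and T. Peternell, \emph{Algebraic integrability of foliations with numerically trivial canonical bundle}, Invent. Math. 216 (2019).

\bibitem{Hu} D. Huybrechts, \emph{Compact hyperk\"ahler manifolds: basic results}, Invent. Math. 135 (1999); erratum, 152 (2003).

\bibitem{Le} F. Ledrappier, \emph{Positivity of the exponent for stationary sequences of matrices}, in Lecture Notes in Math. 1186, Springer, 1986.

\bibitem{LL} E. Looijenga and V. Lunts, \emph{A Lie algebra attached to a projective variety}, Invent. Math. 129 (1997).

\bibitem{OAI} OpenAI, \emph{The strong hyperk\"ahler SYZ conjecture}, preprint, 2026.

\bibitem{SV} A. Soldatenkov and M. Verbitsky, \emph{$k$-symplectic structures and absolutely trianalytic subvarieties in hyperk\"ahler manifolds}, arXiv:1409.1100.

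\bibitem{V1} M. Verbitsky, \emph{Tri-analytic subvarieties of hyperk\"ahler manifolds}, Geom. Funct. Anal. 5 (1995).

\bibitem{V2} M. Verbitsky, \emph{Cohomology of compact hyperk\"ahler manifolds and its applications}, Geom. Funct. Anal. 6 (1996).

\bibitem{V3} M. Verbitsky, \emph{Trianalytic subvarieties of the Hilbert scheme of points on a K3 surface}, Geom. Funct. Anal. 8 (1998).

\end{thebibliography}

\end{document}
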